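\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\LD}{\mathsf{LD}}
\newcommand{\BE}{\mathsf{BE}}
\newcommand{\BA}{\mathsf{BA}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz transforms and Lipschitz graphs in arbitrary codimension]{The Riesz transform and Lipschitz graphs for general Radon measures in arbitrary codimension}
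\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le n<d$ and let $\mu$ be a Radon measure in $\R^d$ with growth of order $n$. We prove that if, in one ball, $\mu$ is close to an $n$-plane and its $n$-dimensional Riesz transform has small $L^2(\mu)$ oscillation, then almost all the mass of that ball lies on a Lipschitz graph of small slope. No lower density bound is assumed. This gives an analogue of L\'eger's theorem in every dimension and codimension. As a consequence, the David--Semmes problem for general sets of finite $\HH^n$ measure has a positive answer whenever, at almost every point, a single non-zero blow-up is contained in an $(n+1)$-plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

David and Semmes \cite{DS} asked whether an $n$-AD-regular measure in $\R^d$ with $L^2$ bounded $n$-dimensional Riesz transform must be uniformly rectifiable. This was proved for $n=1$ in \cite{MMV} and for $n=d-1$ in \cite{NToV}, and a solution for $2\le n\le d-2$ has recently been announced in \cite{O}. The version of the problem without AD-regularity asks whether a set $E$ with $\HH^n(E)<\infty$ is $n$-rectifiable when the Riesz transform is bounded in $L^2(\HH^n|_E)$. This is known for $n=1$ \cite{Leger} and for $n=d-1$ \cite{ENV,NToV2}, and it is open otherwise; see the survey \cite{T-icm}. The difficulty is that the lower density may vanish. In the present paper we overcome this difficulty, in all codimensions, for measures which are flat at one scale.

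We need some notation. Fix integers $1\le n<d$. A Radon measure $\mu$ in $\R^d$ has growth $C$ if $\mu(B(x,r))\le Cr^n$ for all $x$ and $r$. We set
$$K(x)=\frac{x}{|x|^{n+1}},\qquad \RR_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y),$$
and we say that $\RR_\mu$ is bounded in $L^2(\mu)$ if the operators $f\mapsto\RR_\ve(f\mu)$ are bounded there uniformly in $\ve$. For a ball $B$ of radius $r(B)$ and an $n$-plane $L$, let
$$\Theta_\mu(B)=\frac{\mu(B)}{r(B)^n},\qquad P_\mu(B)=\sum_{j\ge0}2^{-j}\Theta_\mu(2^jB),\qquad
\beta^L_\mu(B)=\int_B\frac{\dist(x,L)}{r(B)^{n+1}}\,d\mu(x).$$
If $\psi:\R^d\to\R^d$ is Lipschitz, has compact support and satisfies $\int\psi\,d\mu=0$, then $\langle\RR\mu,\psi\rangle$ denotes the integral $\int\RR\mu\cdot\psi\,d\mu$, defined by antisymmetry as in Section \ref{secriesz}.

The main result reads as follows.

\begin{theorem}\label{teo1}
Given $C_0,\tau>0$, there are $\delta,\ve>0$, depending only on $n,d,C_0,\tau$, with the following property. Let $\mu$ be a Radon measure in $\R^d$ and $B$ a ball such that:
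\begin{itemize}
\item[(a)] $P_\mu(B)\le C_0$, and $\mu(B(x,r))\le C_0r^n$ for $x\in B$ and $0<r\le r(B)$.
\item[(b)] $\beta_\mu^L(B)\le\delta$ for some $n$-plane $L$.
\item[(c)] For every Lipschitz $\psi$ with compact support in $B$ and $\int\psi\,d\mu=0$,
$$|\langle\RR\mu,\psi\rangle|\le\ve\,r(B)^{n/2}\|\psi\|_{L^2(\mu)}.$$
\end{itemize}
Then there is a graph $\Gamma$ over $L$, with Lipschitz constant at most $\tau$, such that
$$\mu(B\setminus\Gamma)\le\tau\,r(B)^n.$$
\end{theorem}

When $\RR\mu$ exists as a function, (c) says that $\int_B|\RR\mu-c|^2d\mu\le\ve^2r(B)^n$ for some constant vector $c$.

The closest earlier result is due to Girela-Sarri\'on and Tolsa \cite{GT}. They assume in addition that $d=n+1$, that $\mu(B)\approx r(B)^n$ and that the Riesz transform is bounded in $L^2(\mu|_B)$, and they place a fixed small proportion of $\mu|_B$ on a uniformly rectifiable set. Tolsa \cite{T-new} has since obtained other criteria of this type, also in codimension one. Theorem \ref{teo1} has no restriction on the codimension and needs no bound on the operator norm. Its conclusion is that of L\'eger's theorem on measures of small Menger curvature \cite{Leger}.

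We turn to the application to the David--Semmes problem. Put
$$\Theta^*(x,\mu)=\limsup_{r\to0}\Theta_\mu(B(x,r)),\qquad\beta_\mu(x,r)=\inf_L\beta^L_\mu(B(x,r)).$$
A \emph{blow-up} of $\mu$ at $x$ is a weak limit of measures $r_j^{-n}\mu(x+r_j\,\cdot)$ with $r_j\to0$.

\begin{theorem}\label{teo2}
There is $\delta_0=\delta_0(n,d)>0$ such that the following holds. Let $\mu$ be a finite Radon measure in $\R^d$ with $0<\Theta^*(x,\mu)<\infty$ $\mu$-a.e., and assume that $\RR_\mu$ is bounded in $L^2(\mu)$. Suppose that $\mu$-a.e.\ $x$ satisfies at least one of these conditions:
\begin{itemize}
\item[(i)] $\limsup_{r\to0}\beta_\mu(x,r)\le\delta_0\,\Theta^*(x,\mu)$.
\item[(ii)] Some non-zero blow-up of $\mu$ at $x$ is supported in an $(n+1)$-plane.
\end{itemize}
Then $\mu$ is $n$-rectifiable.
\end{theorem}

\begin{corollary}\label{coro}
Let $E\subset\R^d$ be a Borel set with $\HH^n(E)<\infty$ which is contained in countably many $(n+1)$-dimensional $C^1$ submanifolds. If the Riesz transform is bounded in $L^2(\HH^n|_E)$, then $E$ is $n$-rectifiable.
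\end{corollary}

Rectifiable measures satisfy both (i) and (ii) almost everywhere. So Theorem \ref{teo2} makes the general David--Semmes problem equivalent to the existence of one blow-up as in (ii) at almost every point. We do not prove that such a blow-up always exists, and the problem for arbitrary sets remains open.

\section{Preliminaries}

\subsection{Notation}
Balls are open. We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $n$, $d$, the growth constants, and any other parameters indicated. Points of $\R^d$ are written $y=(y',y'')\in\R^n\times\R^{d-n}$, and $D(y',r)$ is a ball of $\R^n$. A measure is $n$-rectifiable if it is absolutely continuous with respect to $\HH^n$ and is carried by countably many $n$-dimensional Lipschitz graphs. We use freely the density and differentiation theorems in \cite{Mattila}. We set
$$\chi(y)=(1+|y|)^{-n-1},\qquad w(y)=(1+|y|)^{-n-3}.$$
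If $\sigma$ has growth $C$, then
\begin{equation}\label{growth}
\int_{|y-z|<s}|y-z|^{1-n}d\sigma(z)\lesssim s,\qquad\int_{|y-z|>s}|y-z|^{-n-1}d\sigma(z)\lesssim\frac1s,
\end{equation}
and so, by Cauchy--Schwarz, for $T\ge1$,
\begin{equation}\label{tail}
\int_{|y|>T}|u(y)|\,|y|^{-n-2}d\sigma(y)\lesssim T^{-1/2}\|u\|_{L^2(w\sigma)}.
\end{equation}

\subsection{Riesz transforms}\label{secriesz}
A \emph{test function} for $\sigma$ is a vector valued Lipschitz function $v$ with compact support and $\int v\,d\sigma=0$. Let $\sigma$ have compact support and growth $C$. For Lipschitz maps $u,v$ we define
$$\BB_\sigma(u,v)=\iint\frac{(u(y)-u(z))\cdot(v(y)-v(z))}{|y-z|^{n+1}}\,d\sigma(y)\,d\sigma(z),$$
$\EE_\sigma(v)=\BB_\sigma(v,v)$, and $\|v\|_*^2=\|v\|_{L^2(\sigma)}^2+\EE_\sigma(v)$. We write $\EE_{\sigma,B}(v)$ when the double integral is restricted to $B\times B$. We set
$$\langle\RR\sigma,\psi\rangle=\tfrac12\BB_\sigma(\id,\psi)=\lim_{\ve\to0}\int\RR_\ve\sigma\cdot\psi\,d\sigma.$$
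For $\mu$, $B$, $\psi$ as in Theorem \ref{teo1}, with $x_B$ the center of $B$, we set
\begin{equation}\label{far}
\begin{gathered}
\langle\RR\mu,\psi\rangle=\langle\RR(\mu|_B),\psi\rangle+\int g_B\cdot\psi\,d\mu,\\
g_B(x)=\int_{B^c}\bigl(K(x-y)-K(x_B-y)\bigr)\,d\mu(y).
\end{gathered}
\end{equation}
The two definitions agree when both apply.

Two elementary facts will be used often. If $g$ is affine with linear part $G$, then
\begin{equation}\label{affine}
\BB_\sigma(g,v)=2\langle\RR\sigma,G^Tv\rangle.
\end{equation}
If $m_Bv$ denotes the $\sigma$-mean of $v$ on a ball $B$, then
\begin{equation}\label{poinc}
\int_B|v-m_Bv|^2d\sigma\le\frac{(2r(B))^{n+1}}{\sigma(B)}\,\EE_{\sigma,B}(v).
\end{equation}

\subsection{Weak limits}
Fix a smooth non-decreasing function $\zeta$ which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and let $k_s(z)=\zeta(|z|/s)|z|^{-n-1}$. For any $\sigma$ with growth $C$, define
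\begin{align*}
\Lambda_{\sigma,s}v(y)&=\int(v(y)-v(z))\,k_s(y-z)\,d\sigma(z),\\
T_s\sigma(y)&=\int\bigl((y-z)\,k_s(y-z)+\chi(z)z\bigr)\,d\sigma(z).
\end{align*}
So $T_s\sigma$ is a truncated Riesz transform, renormalized at infinity. If $v$ is a test function, its vanishing mean gives $\Lambda_{\sigma,s}v(y)=O(|y|^{-n-2})$ at infinity. If moreover $v$ is $\R^d$-valued, Fubini's theorem gives
$$\int y\cdot\Lambda_{\sigma,s}v(y)\,d\sigma(y)=\int v\cdot T_s\sigma\,d\sigma.$$
Following Jaye and Nazarov \cite{JN}, we call $\sigma$ \emph{reflectionless} if these integrals tend to $0$ as $s\to0$ for every such $v$. A reflectionless measure supported in an affine subspace is reflectionless in that subspace. If $\sigma$ is reflectionless and $T_s\sigma$ converges in $L^1_{loc}(\sigma)$, the limit is constant.

\begin{lemma}\label{lemlim}
Let $\sigma_j$ be compactly supported measures with growth $C_1$ which converge weakly to $\sigma\ne0$. Let $u_j$ be Lipschitz maps such that $u_j\sigma_j\to u\sigma$ weakly, $\sup_j\|u_j\|_{L^2(w\sigma_j)}<\infty$, and $\sup_j\EE_{\sigma_j,B}(u_j)<\infty$ for every ball $B$. Assume that $\BB_{\sigma_j}(u_j,v_j)\to0$ whenever the $v_j$ are test functions for $\sigma_j$ with uniformly bounded supports and Lipschitz constants. Then, for every test function $v$ for $\sigma$,
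$$\lim_{s\to0}\int u\cdot\Lambda_{\sigma,s}v\,d\sigma=0.$$
In particular, if the last assumption holds for $u_j=\id$, then $\sigma$ is reflectionless.
\end{lemma}

\begin{proof}
Take a Lipschitz bump $\vphi\geq0$ with $\int\vphi\,d\sigma>0$. There are vectors $c_j\to0$ such that $v_j=v-c_j\vphi$ is a test function for $\sigma_j$. By symmetry, Cauchy--Schwarz and \eqref{growth},
$$\BB_{\sigma_j}(u_j,v_j)=2\int u_j\cdot\Lambda_{\sigma_j,s}v_j\,d\sigma_j+O(s^{1/2}),$$
uniformly in $j$, for $s<1$. For fixed $s$, the functions $\Lambda_{\sigma_j,s}v_j$ converge locally uniformly to $\Lambda_{\sigma,s}v$, and they are bounded by $C(s)(1+|y|)^{-n-2}$. By \eqref{tail} we may let $j\to\infty$, and we get $\int u\cdot\Lambda_{\sigma,s}v\,d\sigma=O(s^{1/2})$. For $u_j=\id$, the two uniform bounds follow from \eqref{growth}.
\end{proof}

\subsection{Scheme of the proof}
As in \cite{GT}, the heart of the matter is to show that a flat measure whose Riesz transform is almost constant cannot lose its density on a large set. The idea that we take from \cite{GT}, which has its roots in \cite{ENV,NToV}, is the following. One reweights a smoothed measure so as to minimize an integral of its own Riesz transform. The first variation turns smallness in mean into a pointwise inequality on the support, and the maximum principle extends this inequality to the complement.

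This argument needs a harmonic kernel, which we do not have if $d>n+1$. So we apply it only to limit measures which lie in an $(n+1)$-plane. This is done in Section \ref{secvar}, after a reduction in Section \ref{secmain}. The components of $\RR$ normal to the approximating plane are treated in Section \ref{secdecay}, where we prove that flatness improves from one scale to the next at every ball of non-small density. The compactness scheme there is that of De Giorgi and Allard \cite{Allard}, with a nonlocal Caccioppoli inequality as in \cite{Kassmann}. The fact that the normal components linearize to a first order operator acting on the height appears in \cite{T-pv}. To the best of our knowledge, propagation of flatness through this linearization is also the mechanism behind \cite{O}, and we claim no novelty for it in the AD-regular case. No result from \cite{O} is used. In Sections \ref{secstop} and \ref{secgraph} we run a stopping time argument modelled on \cite{Leger}. Theorem \ref{teo2} is proved in Section \ref{secfin}.

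\section{The Main Lemma}\label{secmain}

\begin{mlemma}\label{main}
Given $C_1,C_2>0$ and $s,\tau\in(0,1/10)$, there is $\delta>0$ such that the following holds. Let $B_0$ be a ball of radius $1$, $L$ an $n$-plane, and $\sigma$ a measure on $B_0$ with growth $C_1$. Assume that:
\begin{itemize}
\item[(a)] $\int\dist(y,L)^2d\sigma(y)\le\delta$.
\item[(b)] There are $f$ with $\|f\|^2_{L^2(\sigma)}\le\delta$ and a $C_2$-Lipschitz map $g$ on $(1-s/2)B_0$ such that $\langle\RR\sigma,\psi\rangle=\int(f+g)\cdot\psi\,d\sigma$ for all test functions $\psi$ supported in $(1-s/2)B_0$.
\end{itemize}
Then $\sigma((1-s)B_0\setminus\Gamma)\le\tau$ for some $\tau$-Lipschitz graph $\Gamma$ over $L$.
\end{mlemma}

\begin{proof}[Proof of Theorem \ref{teo1} using the Main Lemma]
We may assume $B=B(0,1)$ and $\delta<\tau<1/10$. If $L$ misses $2B$, then $\mu(B)\le\delta$ and we are done. Otherwise $\dist(\cdot,L)\le3$ on $B$, so that $\sigma=\mu|_B$ satisfies $\int\dist(y,L)^2d\sigma\le3\delta$. By (a), $\sigma$ has growth $2^nC_0$.

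The points of $B\setminus(1-s)B$ within distance $s$ of $L$ project into an annulus of $L$ of radius at most $2$ and width $\lesssim s^{1/2}$. They can be covered by $\lesssim s^{(1-n)/2}$ balls of radius $s^{1/2}$. Therefore
$$\sigma(B\setminus(1-s)B)\le\delta/s+Cs^{1/2}.$$
We fix $s$ so that $Cs^{1/2}\le\tau/4$.

By (c) and the Riesz representation theorem, $\langle\RR\mu,\psi\rangle=\int f\cdot\psi\,d\sigma$ for some $f$ with $\|f\|_{L^2(\sigma)}\le\ve$. The map $g_B$ in \eqref{far} is Lipschitz on $(1-s/2)B$ with constant $\lesssim s^{-n-1}P_\mu(B)$. So for small $\delta$ and $\ve$ the Main Lemma applies, with $g=-g_B$ and with $\tau/2$ in place of $\tau$.
\end{proof}

\section{Reflectionless measures in codimension one}\label{secvar}

\subsection{A variational argument and a maximum principle}
In this subsection $\sigma$ is a measure in $\R^{n+1}$ with growth $C$. Given $c\in\R^{n+1}$ and a unit vector $\xi$, let
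\begin{equation}\label{deff}
f(x)=\xi\cdot\Bigl(\int\bigl(K(x-z)+\chi(z)z\bigr)\,d\sigma(z)-c\Bigr).
\end{equation}
Then $\Delta f=c_n\,\partial_\xi\sigma$ with $c_n>0$. Splitting $\sigma$ into its near and far parts shows that $f\in\mathrm{BMO}(\R^{n+1})$, with respect to Lebesgue measure. Let $f_t$ and $\sigma_t$ be the convolutions of $f$ and $\sigma$ with a standard radial mollifier supported in $B(0,t)$.

\begin{lemma}\label{lemvar}
Suppose that $\int_B|f_t|\,d\sigma_t\to0$ as $t\to0$, for every ball $B$. Then $\partial_\xi\sigma\ge0$ or $\partial_\xi\sigma\le0$.
\end{lemma}

\begin{proof}
We first show that $f^+$ is subharmonic in $\R^{n+1}$. Fix a ball $B$ and $a>0$, and let
$$V(u)=\bigl(a^2+(u^+)^2\bigr)^{1/2}-a.$$
This function is convex, $C^1$ and $1$-Lipschitz, with $0\le V(u)\le|u|$ and $(V')^2\le2V/a$. Write
$$S\nu=(\xi\cdot K)*\nu,\qquad\eta=\sigma_t|_B,\qquad m=\int|f_t|\,d\eta,\qquad\lambda=m^{1/2}+t.$$
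For measurable $b:B\to[0,1]$, put $G_b=f_t-S((1-b)\eta)$ and
$$J(b)=\int V(G_b)\,b\,d\eta+\lambda\int(1-b)\,d\eta.$$
Since $\eta$ has bounded density and $K$ is locally integrable in $\R^{n+1}$, the functions $G_b$ are continuous and uniformly bounded on $B$. If $b_k\to b$ weakly $*$ in $L^\infty(\eta)$, then $G_{b_k}\to G_b$ pointwise. Hence $J$ has a minimizer $b$. Let $G=G_b$ and $\nu=b\eta$. From $J(b)\le J(1)\le m$ we get
\begin{equation}\label{small}
\int V(G)\,d\nu\le m,\qquad\int(1-b)\,d\eta\le m^{1/2}.
\end{equation}

For a Borel set $Z\subset B$, the right derivative of $u\mapsto J((1-u1_Z)b)$ at $0$ is non-negative. That is,
$$0\le-\int_ZV(G)\,d\nu-\int V'(G)\,S(1_Z\nu)\,d\nu+\lambda\,\nu(Z).$$
As $K$ is odd and $Z$ is arbitrary, this means that
$$\Phi:=V(G)-S\bigl(V'(G)\nu\bigr)\le\lambda\qquad\nu\text{-a.e.}$$
By continuity the inequality holds on $\supp\nu$. In $B\setminus\supp\nu$, both $G$ and $S(V'(G)\nu)$ are harmonic, so $\Phi$ is subharmonic there. By the maximum principle, $(\Phi-\lambda)^+$ is subharmonic in all of $B$.

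Now let $t\to0$. By \eqref{small}, the masses of $(1-b)\eta$ and of $V'(G)\nu$ tend to $0$. Since $K$ is locally integrable, the images of these measures under $S$ tend to $0$ in $L^1(B,dx)$. Thus $(\Phi-\lambda)^+\to V(f)$ in $L^1(B,dx)$, and $V(f)$ is subharmonic. Letting $a\to0$, we see that $f^+$ is subharmonic. Replacing $\xi$ by $-\xi$, so is $f^-$.

Suppose that neither $f^+$ nor $f^-$ vanishes a.e. Their means on $B(0,R)$ are non-decreasing in $R$, hence bounded below by a positive constant for large $R$. If the mean of $f$ on $B(0,R)$ were large in modulus, one of these two means would be small, by the John--Nirenberg inequality. So the means of $f$ are bounded for large $R$, and then so are those of $|f|$. The sub-mean value inequality now shows that $f^+$ and $f^-$ are bounded. It also shows that the means of a bounded subharmonic function on $B(0,R)$ tend to its supremum. So each of $f^+$, $f^-$ is positive on a proportion of $B(0,R)$ tending to $1$, which is impossible. Therefore $f=f^+$ or $f=-f^-$, and $\Delta f$ has a sign.
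\end{proof}

\subsection{Two rigidity statements}

\begin{lemma}\label{lemflat}
A reflectionless measure with growth $C$ which is supported in an $n$-plane is a constant multiple of $\HH^n$ on that plane.
\end{lemma}

\begin{proof}
Identify the plane with $\R^n\times\{0\}\subset\R^{n+1}$ and write $\sigma=\rho\,dx$, with $\rho\in L^\infty(\R^n)$. The functions $T_s\sigma$ converge in $L^2_{loc}(\R^n)$ to a representative $F$ of the classical Riesz transform of $\rho$. There is $c$ such that $F=c$ a.e.\ on $\{\rho>0\}$.

Let $\xi$ be horizontal. The restriction of the function $f$ in \eqref{deff} to the plane at height $h\ne0$ is the Poisson integral of $f_0=\xi\cdot(F-c)$ at height $|h|$. So it tends to $f_0$ in $L^1_{loc}(\R^n)$ as $h\to0$. Since $\rho f_0=0$ and $\rho$ is bounded, Lemma \ref{lemvar} applies. Thus $\partial_\xi\rho$ has a sign for every $\xi\in\R^n$.

It follows that $\nabla\rho$ is a measure with constant direction. After a rotation, $\rho=\rho(x_1)$ is non-decreasing and bounded. Suppose that it is not constant. Then $F_1$ is constant on a half-space $\{x_1>x_0\}$. On the other hand, up to additive and non-zero multiplicative constants, $F_1$ equals the Hilbert transform
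$$\int\bigl(\log|x_1-t|-\log(1+|t|)\bigr)\,d\rho(t).$$
The mean of the integrand over $x_1\in[R,2R]$ is bounded below uniformly in $t$ and $R\geq1$, and it tends to $\infty$ with $R$. Fatou's lemma gives a contradiction.
\end{proof}

The next lemma is needed only for part (ii) of Theorem \ref{teo2}. It uses three known facts about a measure $\sigma$ in $\R^{n+1}$ with growth $C$ such that $\RR_\sigma$ is bounded in $L^2(\sigma)$. The restriction of $\sigma$ to $\{\Theta^*(\cdot,\sigma)>0\}$ is $n$-rectifiable \cite{NToV2}. If $\Theta^*(\cdot,\sigma)=0$ $\sigma$-a.e., then principal values exist $\sigma$-a.e.\ for $L^2(\sigma)$ functions \cite{MV}. The maximal truncated Riesz transform is bounded in $L^2(\sigma)$ \cite{NTV}.

\begin{lemma}\label{lemrect}
Let $\sigma\ne0$ be a reflectionless measure in $\R^{n+1}$ with growth $C$, and suppose that $\RR_\sigma$ is bounded in $L^2(\sigma)$. Then $\sigma$ has a non-zero $n$-rectifiable part.
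\end{lemma}

\begin{proof}
If not, then $\Theta^*(\cdot,\sigma)=0$ $\sigma$-a.e., and $T_t\sigma$ converges in $L^2_{loc}(\sigma)$ as $t\to0$. The limit is a constant $c$. Define $f$ by \eqref{deff} with this $c$ and any $\xi$. Comparing kernels gives
$$\sup_{|h|\le t}|f_t(y+h)|\le|T_t\sigma(y)-c|+C\,P_\sigma(B(y,t)).$$
The last term is bounded and tends to $0$ $\sigma$-a.e. So Lemma \ref{lemvar} applies to every $\xi$. Hence $\sigma$ is non-decreasing under the translations in some orthant, and $\sigma(B(0,R))\gtrsim R^{n+1}$ for large $R$. This contradicts the growth condition.
\end{proof}

\section{Decay of the excess}\label{secdecay}

Let $\sigma$ be a compactly supported measure in $\R^d$ with growth $C_1$. We define the \emph{excess} by
\begin{equation}\label{defe}
e(x,r)^2=\inf_L\,r\int\frac{\dist(y,L)^2}{(r+|y-x|)^{n+3}}\,d\sigma(y),
\end{equation}
where $L$ runs over the $n$-planes. The infimum is attained. For a ball $B$ of radius $r$, let $\TT(B)$ be the set of $\R^d$-valued test functions $\psi$ supported in $B$ with $\|\psi\|^2_{L^2(\sigma)}+r\,\EE_\sigma(\psi)\le1$, and let
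$$\gamma(B)=r^{-n/2}\sup_{\psi\in\TT(B)}|\langle\RR\sigma,\psi\rangle|.$$
Both coefficients are invariant under the rescalings $\sigma\mapsto r^{-n}\sigma(x+r\,\cdot)$.

\begin{lemma}\label{lemdecay}
Given $C_1,\theta_0>0$, there are $\kappa\in(0,1/10)$, $M>1$ and $C_3$ such that, if $\Theta_\sigma(B(x,r))\ge\theta_0$ and $e(x,r)\le1/M$, then
$$e(x,\kappa r)\le\tfrac12\,e(x,r)+C_3\,\gamma(B(x,Mr)).$$
\end{lemma}

\begin{proof}
We always have $e(x,\kappa r)\le\kappa^{-(n+2)/2}e(x,r)$. So it suffices to obtain $e(x,\kappa r)\le e(x,r)/2$ under the extra assumption $\gamma(B(x,Mr))\le M^{-n-2}e(x,r)$. The value of $\kappa$ will be fixed in Step 4.

Suppose that this fails for every $M=j$. After rescaling, we have measures $\sigma_j$ with $\sigma_j(B(0,1))\ge\theta_0$ whose excesses $e_j=e(0,1)$ satisfy $0<e_j\le1/j$ and $e(0,\kappa)>e_j/2$. Moreover,
\begin{equation}\label{almost}
|\langle\RR\sigma_j,\psi\rangle|\le\frac{e_j}{j}\,\|\psi\|_*\quad\text{for all test functions supported in $B(0,j)$.}
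\end{equation}
After a rotation, the optimal plane is $\R^n\times\{a_j\}$, and $|a_j|\le2$ for large $j$. Put $h_j(y)=y''-a_j$, so that $\|h_j\|_{L^2(w\sigma_j)}=e_j$. Along a subsequence, $a_j\to a$, $\sigma_j\to\sigma_\infty$ and $e_j^{-1}h_j\sigma_j\to u\sigma_\infty$ weakly, with $\|u\|_{L^2(w\sigma_\infty)}\le1$.

\smallskip
\emph{Step 1: the limit measure.}
The measure $\sigma_\infty$ is supported in $\R^n\times\{a\}$. It is reflectionless by \eqref{almost} and Lemma \ref{lemlim}. By Lemma \ref{lemflat}, it equals $\rho_0\HH^n$ on this plane, for a constant $\rho_0\gtrsim\theta_0$.

\smallskip
\emph{Step 2: a Caccioppoli inequality.}
Let $g_j:\R^d\to\R^{d-n}$ be affine maps whose linear parts have norm at most $2$, with $\|g_j\|_{L^2(w\sigma_j)}=O(e_j)$. We claim that:
\begin{itemize}
\item[(A)] $\EE_{\sigma_j,B(0,T)}(g_j)=O(e_j^2)$ for each $T\ge2$.
\item[(B)] If $e_j^{-1}g_j\sigma_j\to0$ weakly, then $\int_{B(0,2)}|g_j|^2d\sigma_j=o(e_j^2)$.
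\end{itemize}
Take a Lipschitz function $\vphi$ with $1_{B(0,T)}\le\vphi\le1_{B(0,2T)}$. Let $g=g_j-m_j$, where $m_j$ is chosen so that $\int\vphi^2g\,d\sigma_j=0$. Then $m_j=O(e_j)$, and $m_j=o(e_j)$ in case (B). We use the identity
\begin{align*}
|\vphi g(y)-\vphi g(z)|^2&=(g(y)-g(z))\cdot(\vphi^2g(y)-\vphi^2g(z))\\
&\quad+(\vphi(y)-\vphi(z))^2\,g(y)\cdot g(z).
\end{align*}
It gives
\begin{equation}\label{cacc}
\EE_{\sigma_j}(\vphi g)=\BB_{\sigma_j}(g,\vphi^2g)+\iint k(y,z)\,g(y)\cdot g(z)\,d\sigma_j(y)\,d\sigma_j(z),
\end{equation}
where
$$k(y,z)=\frac{(\vphi(y)-\vphi(z))^2}{|y-z|^{n+1}}-\vphi(y)^2\chi(z)-\vphi(z)^2\chi(y).$$
The last two terms of $k$ contribute nothing to \eqref{cacc}, by the choice of $m_j$.

With constants depending on $T$, we have $|k(y,z)|\lesssim|y-z|^{1-n}$ if $|y|,|z|\le4T$, and $|k(y,z)|\lesssim1_{B(0,2T)}(y)\,|z|^{-n-2}$ if $|z|>4T$. Also, $k$ is symmetric. By Schur's test, \eqref{growth} and \eqref{tail}, the double integral in \eqref{cacc} is $O(e_j^2)$. In the same way, the region $|y-z|<s$ contributes $O(se_j^2)$, and the region $\max(|y|,|z|)>T'$ contributes $O(T'^{-1/2}e_j^2)$. Away from these regions $k$ is continuous with compact support. Hence, in case (B), the double integral is $o(e_j^2)$.

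Next, \eqref{growth} gives $\|\vphi^2g\|_*\lesssim\|\vphi g\|_*\lesssim\EE_{\sigma_j}(\vphi g)^{1/2}+e_j$. So, by \eqref{affine} and \eqref{almost},
$$|\BB_{\sigma_j}(g,\vphi^2g)|\lesssim\frac{e_j}{j}\bigl(\EE_{\sigma_j}(\vphi g)^{1/2}+e_j\bigr).$$
Thus $\EE_{\sigma_j}(\vphi g)$ is $O(e_j^2)$, which proves (A), and it is $o(e_j^2)$ in case (B). In that case \eqref{poinc} shows that $g_j$ is within $o(e_j)$ of a constant vector in $L^2(\sigma_j|_{B(0,2)})$. Testing against a bump function supported in $B(0,2)$ and equal to $1$ on $B(0,1)$, we see that this constant is $o(e_j)$. This proves (B).

\smallskip
\emph{Step 3: the limit height is affine.}
By (A), \eqref{affine} and \eqref{almost}, Lemma \ref{lemlim} applies to $u_j=h_j/e_j$. Regard $u$ as a function on $\R^n$. Since $\sigma_\infty$ has constant density, we obtain
$$\int_{\R^n}u\cdot(-\Delta)^{1/2}v\,dy=0$$
for all $v\in C_c^\infty$ with mean zero. For Schwartz functions $v$ with mean zero, $(1+|y|)^{n+2}|(-\Delta)^{1/2}v(y)|$ is bounded by a Schwartz seminorm of $v$. By \eqref{tail} and density, the identity extends to these functions. So $\widehat u$ is supported at the origin and $u$ is a polynomial. As $\|u\|_{L^2(w\sigma_\infty)}\le1$, it is affine, and $|u(y')|\le C(\theta_0)(1+|y'|)$.

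\smallskip
\emph{Step 4: the contradiction.}
Let $g_j(y)=h_j(y)-e_ju(y')$. Then $\|g_j\|_{L^2(w\sigma_j)}\le C_4e_j$, where $C_4$ depends only on $n,d,C_1,\theta_0$. Also $e_j^{-1}g_j\sigma_j\to0$ weakly. The set $\{g_j=0\}$ is an $n$-plane whose distance from $y$ is at most $|g_j(y)|$. Using this plane in \eqref{defe}, and applying (B), we get
\begin{align*}
e(0,\kappa)^2&\le\kappa^{-n-2}\int_{B(0,2)}|g_j|^2d\sigma_j+\kappa\int_{|y|\ge2}\frac{|g_j|^2}{|y|^{n+3}}\,d\sigma_j\\
&\le o(e_j^2)+2^{n+3}\kappa\,C_4^2\,e_j^2.
\end{align*}
If $\kappa$ is chosen with $2^{n+3}\kappa C_4^2\le1/8$, this contradicts $e(0,\kappa)>e_j/2$.
\end{proof}

To sum the errors in Lemma \ref{lemdecay} we will use the following Bessel inequality.

\begin{lemma}\label{lembessel}
For $k\ge0$, let $\mathcal F_k$ be a finite family of balls of radius $t_k=\kappa^kt_0$, with overlap at most $N$, and with $\Theta_\sigma(B)\ge\theta$ for $B\in\mathcal F_k$. If $\psi_B\in\TT(B)$ for each $B$, then
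$$\sum_k\sum_{B\in\mathcal F_k}\Bigl|\int f\cdot\psi_B\,d\sigma\Bigr|^2\le C(n,N,\theta,\kappa)\,\|f\|^2_{L^2(\sigma)}.$$
\end{lemma}

\begin{proof}
Given scalars $c_B$, put $v_k=\sum_{\mathcal F_k}c_B\psi_B$ and $s_k^2=\sum_{\mathcal F_k}c_B^2$. Bounded overlap gives $\|v_k\|^2_{L^2(\sigma)}\le Ns_k^2$ and $\EE_\sigma(v_k)\le2Ns_k^2/t_k$. For $l>k$, the vanishing means of the $\psi_B$ and \eqref{poinc} yield
\begin{align*}
\Bigl|\int v_k\cdot v_l\,d\sigma\Bigr|&\le s_l\Bigl(\sum_{B\in\mathcal F_l}\int_B|v_k-m_Bv_k|^2d\sigma\Bigr)^{1/2}\\
&\lesssim s_l\bigl(t_l\,\EE_\sigma(v_k)\bigr)^{1/2}\lesssim\kappa^{(l-k)/2}s_ks_l.
\end{align*}
So $\|\sum v_k\|_{L^2(\sigma)}^2\lesssim\sum s_k^2$, and the lemma follows by duality.
\end{proof}

\section{The stopping time and the low density points}\label{secstop}

In this section and the next we assume the hypotheses of the Main Lemma, with $L=\R^n\times\{0\}$. We put $\alpha=\tau/2$. The remaining parameters are chosen in the following order: a density threshold $\theta_0$; the constants $\kappa,M$ of Lemma \ref{lemdecay}; a small $\ve_0<1/M$; an initial radius $r_0\le s/(4M)$; and $\delta$. Except in the Key Lemma, implicit constants may now depend on $C_1,C_2,\theta_0,\kappa,M$. They never depend on $\ve_0,r_0,\delta$.

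\begin{lemma}\label{lemplanes}
Let $\Theta_\sigma(B(x,r))\ge\theta_0$, and let $L_1,L_2$ be $n$-planes with
$$\int_{B(x,r)}\dist(y,L_i)^2d\sigma\le b^2r^{n+2},\qquad i=1,2.$$
If $b$ is small enough, then $\dist(y,L_2)\lesssim b\,(r+|y-x|)$ for $y\in L_1$. If, in addition, $L_1$ is the graph of an affine map $\ell_1$ of slope at most $1/2$, then $L_2$ is the graph of an affine map $\ell_2$, and
$$|\ell_1(x')-\ell_2(x')|+r\,|\nabla\ell_1-\nabla\ell_2|\lesssim br.$$
\end{lemma}

\begin{proof}
By Chebyshev's inequality, the points of $B(x,r)$ within distance $Cbr$ of both planes have mass at least $\theta_0r^n/2$. By the growth condition, the points of $B(x,r)$ within distance $cr$ of an $(n-1)$-plane have mass $\lesssim cr^n$. So, for small $c$, we can choose successively points $y_0,\dots,y_n$ in the first set, each at distance at least $cr$ from the affine span of the previous ones. Every point $y$ of the $n$-plane that they span is within $Cb(r+|y-x|)$ of both $L_1$ and $L_2$. The three planes have the same dimension, so the lemma follows for small $b$.
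\end{proof}

Let $r_k=\kappa^kr_0$. For $k\ge1$, put $b_k(x)=e(x,r_k)$ and let $L_{x,k}$ be a plane attaining this excess. For $k=0$, put $L_{x,0}=L$ and $b_0(x)=b_0=(\delta r_0^{-n-2})^{1/2}$. By (a) in the Main Lemma, $b_0^2$ bounds the expression in \eqref{defe} for the plane $L$ and $r=r_0$. We take $\delta$ so small that $b_0\le\ve_0$. Directly from the definitions, if $|x-z|\le10r_k$ and $t\in\{r_k,r_{k+1}\}$, then
\begin{equation}\label{compare}
e(x,t)^2+t^{-n-2}\int_{B(x,t)}\dist(y,L_{z,k})^2d\sigma\lesssim b_k(z)^2.
\end{equation}

We define sets $X_0\supset X_1\supset\cdots$ inductively. A point $x\in(1-s)B_0$ belongs to $X_k$ if it belongs to all the previous sets and satisfies:
\begin{itemize}
\item[(1)] $\Theta_\sigma(B(x,t))\ge\theta_0$ for $r_k\le t\le r_0$.
\item[(2)] $b_k(x)\le\ve_0$ and $\dist(x,L_{x,k})\le\ve_0r_k$.
\item[(3)] $L_{x,k}$ is the graph of an affine map $\ell_{x,k}:\R^n\to\R^{d-n}$ of slope at most $\alpha$.
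\end{itemize}
Let $X_\infty=\bigcap_kX_k$. A point of $X_k\setminus X_{k+1}$ is put in $\LD$ (low density), $\BE$ (big excess) or $\BA$ (big angle), according as the first condition that fails at level $k+1$ is (1), (2) or (3). We add to $\LD$ the points of $(1-s)B_0\setminus X_0$ within distance $\ve_0r_0$ of $L$. The other points of $(1-s)B_0\setminus X_0$ have mass at most $\delta(\ve_0r_0)^{-2}$. All the estimates below are for the outer measure $\sigma$, so measurability plays no role.

\begin{lemma}\label{lemcone}
If $\ve_0$ is small enough, then for $x,y\in X_k$,
$$|x''-y''|\le2\alpha\,|x'-y'|+C\ve_0r_k.$$
\end{lemma}

\begin{proof}
If $|x-y|>r_0$, then $|x''-y''|\le2\ve_0r_0\le2\ve_0|x-y|$, which suffices. Otherwise, let $i\le k$ be the largest index with $|x-y|\le r_i$. By \eqref{compare}, Lemma \ref{lemplanes} and (2), both $x$ and $y$ are within $C\ve_0r_i$ of $L_{x,i}$. So $|x''-y''|\le\alpha|x'-y'|+C\ve_0r_i$. If $i=k$ we are done. If $i<k$, then $r_i<|x-y|/\kappa$, and the last term can be absorbed.
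\end{proof}

\begin{keylemma}\label{key}
If $\ve_0$ is small enough, then $\sigma(\LD)\le C(n,d)\,\theta_0$.
\end{keylemma}

\begin{proof}
The points of $\LD\setminus X_0$ lie within $\ve_0r_0$ of $L$. So they can be covered by $C(n,d)r_0^{-n}$ balls of radius $r_0$ centered at such points. Each of these balls has mass less than $\theta_0r_0^n$.

For $x\in\LD\cap(X_k\setminus X_{k+1})$, choose $t_x\in[r_{k+1},r_k)$ with $\sigma(B(x,t_x))<\theta_0t_x^n$. By Vitali's covering lemma, we can select points $x$ whose discs $D(x',t_x/10)$ are disjoint, in such a way that for each $y\in\LD\cap X_0$ there is a selected $x$ with $t_y\le2t_x$ and $|x'-y'|\le3t_x/10$. Both points belong to a set $X_k$ with $r_k\le2t_x/\kappa$. For small $\ve_0$, Lemma \ref{lemcone} then gives $y\in B(x,t_x)$. The selected discs lie in a disc of radius $2$. Hence $\sigma(\LD\cap X_0)\le\theta_0\sum t_x^n\le C(n)\theta_0$.
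\end{proof}

Let $N_k$ be a maximal $r_k$-separated subset of $X_k$, and set
$$E_k=\sum_{z\in N_k}b_k(z)^2\,r_k^n.$$

\begin{lemma}\label{lemsum}
We have $\sum_kE_k\lesssim r_0^2+\delta r_0^{-n-2}$.
\end{lemma}

\begin{proof}
The balls $B(x,r_k)$, $x\in N_k$, have bounded overlap and mass at least $\theta_0r_k^n$. Therefore
\begin{equation}\label{count}
\#N_k\,r_k^n\lesssim1,\qquad\#\bigl(N_k\cap B(z,r_i)\bigr)\,r_k^n\lesssim r_i^n\quad(i\le k).
\end{equation}
For $z\in N_i$, let $B_{z,i}=B(z,2Mr_i)$. This ball is contained in $(1-s/2)B_0$. Put $G_i=\sum_{z\in N_i}\gamma(B_{z,i})^2r_i^n$. We use (b) in the Main Lemma. Since test functions have mean zero, the map $g$ contributes at most $Cr_i$ to $\gamma(B_{z,i})$. The contribution of $f$ is controlled by Lemma \ref{lembessel}. So
$$\sum_iG_i\lesssim\|f\|^2_{L^2(\sigma)}+\sum_ir_i^2\lesssim\delta+r_0^2.$$

If $x\in X_k$, then Lemma \ref{lemdecay} applies at $x$ with the radii $r_0,\dots,r_{k-1}$. Iterating it and using Cauchy--Schwarz, we get
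$$b_k(x)^2\lesssim2^{-k}b_0^2+\sum_{i<k}2^{i-k}\gamma(B(x,Mr_i))^2.$$
For each $i$ there is $z\in N_i$ with $|x-z|<r_i$, and then $\gamma(B(x,Mr_i))\lesssim\gamma(B_{z,i})$. Summing over $x\in N_k$ with the help of \eqref{count} gives
$$E_k\lesssim2^{-k}b_0^2+\sum_{i<k}2^{i-k}G_i.$$
Now sum in $k$.
\end{proof}

\begin{lemma}\label{lemBE}
We have $\sigma(\BE)\lesssim\ve_0^{-2}\sum_kE_k$.
\end{lemma}

\begin{proof}
Let $x\in\BE\cap(X_k\setminus X_{k+1})$ and take $z\in N_k$ with $|x-z|<r_k$. By \eqref{compare} and Lemma \ref{lemplanes}, applied in $B(x,r_{k+1})$,
$$b_{k+1}(x)\lesssim b_k(z),\qquad\dist(x,L_{x,k+1})\le2\dist(x,L_{z,k})+Cb_k(z)r_k.$$
Since (2) fails at level $k+1$, either $b_k(z)\gtrsim\ve_0$ or $\dist(x,L_{z,k})\gtrsim\ve_0r_k$. We use the growth condition in the first case and Chebyshev's inequality in the second. In both cases, the set of such $x$ in $B(z,r_k)$ has mass $\lesssim\ve_0^{-2}b_k(z)^2r_k^n$.
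\end{proof}

\section{Construction of the Lipschitz graph in the Main Lemma}\label{secgraph}

It remains to estimate $\sigma(\BA)$. For this we glue the planes $L_{z,k}$ into a single graph.

By Lemma \ref{lemcone}, the projections $z'$ of the points $z\in N_k$ are $r_k/2$-separated. Take smooth functions $\vphi_{z,k}\ge0$ on $\R^n$, supported in $D(z',4r_k)$, with $|\nabla^m\vphi_{z,k}|\lesssim r_k^{-m}$ for $m\le2$, such that
$$\sum_{z\in N_k}\vphi_{z,k}\le1,\quad\text{with equality on }U_k=\bigcup_{z\in N_k}D(z',3r_k).$$
Since $X_{k+1}\subset X_k$ and $\kappa<1/10$, the functions $\vphi_{z,k+1}$ are supported in $U_k$. Define
$$D_k=\sum_{z\in N_{k+1}}\sum_{p\in N_k}\vphi_{z,k+1}\,\vphi_{p,k}\,(\ell_{z,k+1}-\ell_{p,k}),\qquad A_k=\sum_{i<k}D_i.$$
As $\ell_{p,0}=0$, induction shows that
\begin{equation}\label{Ak}
A_k=\sum_{p\in N_k}\vphi_{p,k}\,\ell_{p,k}\quad\text{on }U_k.
\end{equation}

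\begin{lemma}\label{lemA}
The maps $A_k$ converge uniformly to a map $A$, with
$$\|A-A_k\|_\infty\lesssim\ve_0r_k,\qquad\int_{\R^n}|\nabla A|^2\lesssim\sum_kE_k.$$
\end{lemma}

\begin{proof}
If $\vphi_{z,k+1}\vphi_{p,k}\not\equiv0$, then $|z'-p'|\le5r_k$, and so $|z-p|\le10r_k$ by Lemma \ref{lemcone}. By \eqref{compare} and Lemma \ref{lemplanes},
$$|\nabla^mD_k|\lesssim r_k^{1-m}\sum_{p\in N_k}b_k(p)\,1_{D(p',4r_k)},\qquad m=0,1,2.$$
This gives the first assertion, and also $\|\nabla^mD_k\|_2^2\lesssim r_k^{2-2m}E_k$. Hence, for $l\ge k$,
$$\Bigl|\int\nabla D_k\cdot\nabla D_l\Bigr|=\Bigl|\int\Delta D_k\cdot D_l\Bigr|\lesssim\kappa^{l-k}(E_kE_l)^{1/2},$$
and the second assertion follows.
\end{proof}

\begin{lemma}\label{lemBA}
If $\ve_0$ is small enough, then $\sigma(\BA)\lesssim\alpha^{-2}\sum_kE_k$.
\end{lemma}

\begin{proof}
Let $x\in\BA\cap(X_k\setminus X_{k+1})$, and put $t_x=r_k$ and $D_x=D(x',t_x)\subset U_k$. At level $k+1$, condition (1) holds and (3) fails. So \eqref{compare} and Lemma \ref{lemplanes} show that $\ell_{x,k}$ has slope at least $\alpha-C\ve_0$. By \eqref{Ak} and Lemmas \ref{lemplanes}, \ref{lemcone} and \ref{lemA}, we have $|A-\ell_{x,k}|\lesssim\ve_0r_k$ on $D_x$. By the divergence theorem, the mean of $\nabla A$ on $D_x$ differs from $\nabla\ell_{x,k}$ by at most $C\ve_0$. Thus
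$$\int_{D_x}|\nabla A|^2\gtrsim\alpha^2t_x^n.$$
Select disjoint discs $D_x$, by decreasing size, so that each $D_y$, $y\in\BA$, meets a selected disc with $t_x\ge t_y$. Then $y\in B(x,4t_x)$ by Lemma \ref{lemcone}. Therefore $\sigma(\BA)\lesssim\sum t_x^n\lesssim\alpha^{-2}\int|\nabla A|^2$.
\end{proof}

\begin{proof}[Proof of the Main Lemma \ref{main}]
By Lemma \ref{lemcone}, $|x''-y''|\le\tau|x'-y'|$ for $x,y\in X_\infty$. By Kirszbraun's theorem, $X_\infty$ is contained in a $\tau$-Lipschitz graph $\Gamma$ over $L$. The Key Lemma \ref{key} and Lemmas \ref{lemsum}, \ref{lemBE} and \ref{lemBA} give
$$\sigma((1-s)B_0\setminus\Gamma)\le C(n,d)\,\theta_0+\frac{\delta}{(\ve_0r_0)^2}+C\bigl(\ve_0^{-2}+\alpha^{-2}\bigr)\bigl(r_0^2+\delta r_0^{-n-2}\bigr).$$
We choose $\theta_0$ so that the first term is at most $\tau/2$. Next we fix $\kappa$, $M$ and $\ve_0$. Then we take $r_0$, and finally $\delta$, so small that the other terms add up to at most $\tau/2$.
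\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{secfin}

Since $\Theta^*(\cdot,\mu)<\infty$ a.e., we have $\mu\ll\HH^n$. Suppose that $\mu$ is not $n$-rectifiable. Then there is a compact set $G$ with $\mu(G)>0$ which meets every $n$-dimensional Lipschitz graph in a $\mu$-null set. Shrinking $G$, we find $\lambda,r_1>0$ such that, for $x\in G$,
$$\lambda\le\Theta^*(x,\mu)\le2\lambda,\qquad\mu(B(x,r))\le3\lambda r^n\quad(r\le r_1).$$
Let $\nu=\lambda^{-1}\mu|_G$. This measure has growth $C$ for some $C$, and $\Theta_\nu(B)\le3\cdot2^n$ for all balls of radius at most $r_1/2$. So all sufficiently small balls satisfy (a) in Theorem \ref{teo1} for $\nu$, with $C_0=C_0(n)$.

The functions $\RR_\ve\nu$ are bounded in $L^2(\nu)$. A weak limit $f$ of them satisfies $\langle\RR\nu,\psi\rangle=\int f\cdot\psi\,d\nu$. Choose $x\in G$ which satisfies (i) or (ii), is a $\mu$-density point of $G$, and is an $L^2(\nu)$ Lebesgue point of $f$. Then, uniformly over the test functions $\psi$ supported in $B(x,r)$,
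\begin{equation}\label{leb}
|\langle\RR\nu,\psi\rangle|\le o(r^{n/2})\,\|\psi\|_{L^2(\nu)}\qquad\text{as }r\to0.
\end{equation}

Suppose that (i) holds. There are arbitrarily small $r$ with $\Theta_\nu(B(x,r))\ge1/2$ and $\beta_\nu(x,r)\le3\delta_0$. Let $\delta$ be the constant of Theorem \ref{teo1} for $C_0(n)$ and $\tau=1/4$, and take $\delta_0=\delta/4$. By \eqref{leb}, that theorem gives a Lipschitz graph of positive $\nu$-measure. This contradicts the choice of $G$.

Suppose that (ii) holds. As $x$ is a density point of $G$, some sequence $\nu_j=r_j^{-n}\nu(x+r_j\,\cdot)$ converges weakly to a measure $\sigma\ne0$ supported in an $(n+1)$-plane. The measure $\sigma$ has growth $C$, and it is reflectionless by \eqref{leb} and Lemma \ref{lemlim}. Also, $\RR_\sigma$ is bounded in $L^2(\sigma)$, because the bounds for the smoothly truncated operators pass to weak limits. By Lemma \ref{lemrect}, $\sigma$ has a non-zero rectifiable part. So there are a point $y$ and $\tau>0$ such that
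$$\liminf_{t\to0}\Theta_\sigma(B(y,t))>\tau,\qquad\lim_{t\to0}\beta_\sigma(y,t)=0.$$
Let $\delta$ be the constant of Theorem \ref{teo1} for $C_0(n)$ and this $\tau$. Fix $t$ such that $\Theta_\sigma(B(y,t))>\tau$, $\beta_\sigma(y,t)<\delta$ and $\sigma(\partial B(y,t))=0$. For large $j$, the ball $B_j=B(x+r_jy,tr_j)$ satisfies $\Theta_\nu(B_j)>\tau$. It also satisfies all the hypotheses of Theorem \ref{teo1} for $\nu$, with (c) following from \eqref{leb}. Again some Lipschitz graph has positive $\nu$-measure, a contradiction.\qed

\begin{proof}[Proof of Corollary \ref{coro}]
The measure $\mu=\HH^n|_E$ has positive and finite upper density a.e. Almost every $x\in E$ is a $\mu$-density point of one of the given submanifolds. At such a point, radii which realize the upper density yield, along a subsequence, a non-zero blow-up supported in the tangent $(n+1)$-plane. So (ii) in Theorem \ref{teo2} holds.
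\end{proof}

\end{document}
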